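\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,a4wide}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{thmintro}{Theorem}
\newtheorem{corintro}[thmintro]{Corollary}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Pc}{Pc}
\DeclareMathOperator{\St}{St}
\newcommand{\Res}{\mathrm{Res}_{\mathrm{sph}}}
\newcommand{\Cr}{\mathscr C_{\mathrm{sph}}}
\newcommand{\bd}{\partial_\infty}
\newcommand{\ba}{\underline{\alpha}}
\newcommand{\bb}{\underline{\beta}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[A Tits alternative for buildings]{A Tits alternative in the combinatorial compactification of a building}
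\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be any group acting on a building $X$ of finite rank and type $(W,S)$. We prove that exactly one of the following holds: $G$ has a finite orbit in the combinatorial bordification $\Cr(X)$, or $G$ contains a free subgroup of rank two with quasi-isometrically embedded orbits. In the first case some orbit has at most $N(W)$ points, where $N(W)$ is an explicit integer which is optimal for every type. The existence of a finite orbit had been established by P.-E.~Caprace and J.~L\'ecureux for amenable groups. We deduce a Tits alternative for groups acting on buildings with finite stabilisers. Along the way we prove a conjecture of Caprace and K.~Fujiwara on contracting isometries of non-affine buildings.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Two classical theorems describe the small groups of isometries of a symmetric space of non-compact type. According to C.~Moore \cite{Moo}, a closed subgroup is amenable if and only if it has a finite orbit in the maximal Satake--Furstenberg compactification. According to J.~Tits \cite{Tits}, a linear group in characteristic zero which is not virtually solvable contains a non-Abelian free group.

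The first theorem has a counterpart for buildings. Y.~Guivarc'h and B.~R\'emy \cite{GR} obtained it for Bruhat--Tits buildings. P.-E.~Caprace and J.~L\'ecureux \cite{CL} then attached to an arbitrary building $X$ its \textbf{combinatorial bordification} $\Cr(X)$, which is compact when $X$ is locally finite. They proved that every amenable group of automorphisms has a finite orbit in $\Cr(X)$, and that for locally finite $X$ the point stabilisers in $\Aut(X)$ are amenable \cite[Theorems~1 and~6.1]{CL}.

\medskip
The purpose of this paper is to replace amenability in that theorem by the weakest possible hypothesis, and to determine how small the orbit can be taken. A \textbf{Schottky subgroup} of a group acting on $X$ is a free subgroup of rank two whose orbit maps are quasi-isometric embeddings. A group is \textbf{locally elliptic} if each of its finitely generated subgroups fixes a point of the CAT(0) realisation of $X$. Given a Coxeter system $(W,S)$ and an irreducible subset $J\subset S$, put
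$$
n(J)=\begin{cases}
1 & \text{if $J$ is spherical},\\
\text{the order of the associated finite Weyl group} & \text{if $J$ is affine},\\
2 & \text{otherwise}.
\end{cases}
$$
Let $N(W)$ be the maximum, over all $J\subset S$, of the product $n(J_1)\cdots n(J_k)$, where $J_1,\dots,J_k$ are the irreducible components of $J$. For example $N(W)=(n+1)!$ in type $\tilde A_n$, and $N(W)=2$ if $W$ is infinite and Gromov hyperbolic.

\begin{thmintro}\label{thm:main}
Let $X$ be a building of type $(W,S)$, with $S$ finite, and let $G$ be any group acting on $X$ by automorphisms. The following are equivalent.
\begin{enumerate}[(i)]
\item $G$ has no Schottky subgroup.
\item $G$ has a finite orbit in $\Cr(X)$.
\item $G$ has an orbit of cardinality at most $N(W)$ in $\Cr(X)$.
\item $G$ has a locally elliptic normal subgroup $L$ such that $G/L$ is finitely generated and virtually Abelian.
\end{enumerate}
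For no Coxeter system $(W,S)$ can the number $N(W)$ in \textup{(iii)} be lowered, even if $G$ is assumed amenable.
\end{thmintro}

The building need not be thick or locally finite, and $G$ need not be countable, discrete or type-preserving. The main assertion is that (i) implies (iii). The implication from (ii) to (iv) is a short consequence of \cite{CL}.

\begin{corintro}\label{cor:amenable}
Let $X$ be a locally finite building. A closed subgroup of $\Aut(X)$ is amenable if and only if it contains no discrete free subgroup of rank two, if and only if it has an orbit of cardinality at most $N(W)$ in $\Cr(X)$.
\end{corintro}

\begin{corintro}\label{cor:tits}
Let $G$ act on a building of finite rank with finite point stabilisers. Then every subgroup of $G$ either contains a free group of rank two or is (locally finite)-by-(virtually Abelian). If the point stabilisers have bounded order, then every subgroup either contains a free group of rank two or is finitely generated and virtually Abelian.
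\end{corintro}

The first assertion applies to Kac--Moody groups over finite fields, through their action on the product of their two buildings (see \cite{CR}). The second applies to every group acting properly and cocompactly on a building.

Several special cases were known. Subgroups of Coxeter groups were treated by Noskov and Vinberg \cite{NV}. Osajda and Przytycki \cite{OP} proved the Tits alternative for actions with stabilisers of bounded order on two-dimensional CAT(0) complexes. Le Bars, L\'ecureux and Schillewaert \cite{LLS} proved it for non-elementary actions on buildings of type $\tilde A_2$, using random walks. For buildings of arbitrary type, Karpinski, Osajda and Przytycki \cite{KOP} showed that a uniform lattice is virtually Abelian or contains a free group of rank two; this concerns the lattice itself and not its subgroups. For finite-dimensional CAT(0) cube complexes, the analogue of the equivalence of (i), (ii) and (iv) comes from the work of Caprace and Sageev \cite{CS}; see \cite[Theorem~2.10]{Gen}. To our knowledge, no such alternative was available for arbitrary actions on buildings of arbitrary type.

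\medskip
In the non-affine case we prove a more precise result. Call a point of the visual boundary $\bd X$ \textbf{generic} if it lies in the visual boundary of no proper residue.

\begin{thmintro}\label{thm:nonaffine}
Let $X$ be a building of irreducible, non-spherical, non-affine type and let $G$ be any group acting on $X$. Then one of the following holds.
\begin{enumerate}[(a)]
\item $G$ stabilises a proper residue.
\item $G$ fixes a generic point of $\bd X$, or stabilises a geodesic line whose endpoints are generic.
\item $G$ has a Schottky subgroup all of whose non-trivial elements are contracting isometries.
\end{enumerate}
Moreover, if $G$ fixes no point of $\bd X$, then $G$ stabilises a proper residue or contains a contracting isometry.
\end{thmintro}

The last sentence is Conjecture~1.6 of Caprace and Fujiwara \cite{CF}. They verified it for locally finite buildings whose Weyl group is hyperbolic relative to virtually Abelian subgroups.

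\medskip
Our starting point is a theorem of Izeki \cite{Ize}, by which random walks escape at linear speed unless there is a fixed point at infinity or an invariant flat. This theorem was recently used in \cite{HIJKW} and \cite{Sch} to produce elements of infinite order and non-elliptic elements. Our task is to convert linear escape into a free subgroup. That random elements should play ping-pong is an idea of Guivarc'h \cite{Gui} and Aoun \cite{Aou} for linear groups. In the affine case we use a local-to-global principle in the spirit of Kapovich, Leeb and Porti \cite{KLP}; the version needed here has a short proof, valid for singular directions as well. In the non-affine case the central fact is a \textbf{visibility property} of generic points (Proposition~\ref{prop:visible}). It rests on the Grid Lemma of Caprace and Przytycki, and it takes the place of the local compactness used in Ballmann's theory of rank one isometries \cite[Chapter~III]{Bal}.

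\medskip
Section~\ref{sec:prel} fixes the conventions and reduces the problem to irreducible buildings. Section~\ref{sec:walks} collects what we need on random walks. Affine buildings are treated in Section~\ref{sec:affine}, and Theorem~\ref{thm:nonaffine} is proved in Section~\ref{sec:nonaffine}. The last section contains the proofs of Theorem~\ref{thm:main} and its corollaries.

\section{Preliminaries}\label{sec:prel}

\subsection{Buildings}

Let $X$ be a building of type $(W,S)$, with $S$ finite, endowed with its full apartment system. Automorphisms may permute the types by a symmetry of the Coxeter diagram, and actions need not be faithful. Residues are viewed as sets of chambers; a residue is \textbf{proper} if its type is not $S$.

We identify $X$ with its Davis realisation \cite{Dav}. This is a complete piecewise Euclidean CAT(0) complex with finitely many shapes of cells. Its metric $d$ is quasi-isometric to the gallery distance, its automorphisms are semi-simple, and apartments and residues define closed convex subspaces. Every spherical residue has a \textbf{centre}, and the chambers containing a point $x$ form a spherical residue $\supp(x)$, the \textbf{support} of $x$. A group with bounded orbits fixes a point, and hence stabilises a spherical residue. We give $\overline X=X\cup\bd X$ the cone topology, write $\angle$ for the angular metric on $\bd X$, and put
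$$(x|y)_p=\tfrac12\big(d(p,x)+d(p,y)-d(x,y)\big).$$
We refer to \cite{AB} and \cite{BH} for background. The following facts will be used repeatedly.

\begin{enumerate}
\item[(B1)] The retraction $\rho_{A,C}$ onto an apartment $A$ centred at a chamber $C$ is $1$-Lipschitz and preserves distances to the points of $C$. It maps each residue into a residue of $A$ of the same type.
\item[(B2)] Every geodesic ray lies in an apartment \cite[Theorem~E]{CH}. Given a ray and a chamber, some apartment contains the chamber and a subray \cite[Lemma~5.1]{CL}.
\item[(B3)] Given apartments $A$ and $A'$, there is a type-preserving isomorphism $A\to A'$ fixing $A\cap A'$ pointwise.
\end{enumerate}

\subsection{Residues and products}

Let $\Res(X)$ be the set of spherical residues, and let $\St(\sigma)$ be the discrete set of residues contained in $\sigma$. The space $\Cr(X)$ is the closure of the image of
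$$\Res(X)\to\prod_{\sigma\in\Res(X)}\St(\sigma):\ T\mapsto\big(\sigma\mapsto\proj_\sigma(T)\big).$$

\begin{lemma}\label{lem:residue}
For each residue $R$ there is a map $\Cr(R)\to\Cr(X)$ which is equivariant under the stabiliser of $R$.
\end{lemma}

\begin{proof}
For $\sigma\in\Res(X)$ put $\sigma'=\proj_R(\sigma)$. Let $x$ be a chamber of $R$ and $x'=\proj_{\sigma'}(x)$. By the gate property, the gallery distance from $x$ to any chamber $z$ of $\sigma$ is the sum of those from $x$ to $x'$ and from $x'$ to $z$. Thus $\proj_\sigma(x)=\proj_\sigma(x')$. The continuous equivariant map $f\mapsto\big(\sigma\mapsto\proj_\sigma(f(\sigma'))\big)$ therefore extends the inclusion $\Res(R)\subset\Res(X)$, and so takes $\Cr(R)$ into $\Cr(X)$.
\end{proof}

Say that $X$ has \textbf{small orbits} if every group acting on $X$ without Schottky subgroups has an orbit of cardinality at most $N(W)$ in $\Cr(X)$. Our goal is to show that all buildings have small orbits. Observe that a free subgroup is Schottky as soon as $d(o,wo)\geq c|w|$ for some $c>0$ and all reduced words $w$. In particular, if $X\to X'$ is an equivariant coarsely Lipschitz map, then a Schottky subgroup for $X'$ is one for $X$.

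\begin{lemma}\label{lem:product}
If the irreducible factors of $X$ have small orbits, then so does $X$.
\end{lemma}

\begin{proof}
Write $X=\prod X_i$ and $W=\prod W_i$. Then $N(W)=\prod N(W_i)$ and $\Cr(X)=\prod\Cr(X_i)$, see \cite[Example~2.8]{CL}. Let $G$ act without Schottky subgroups; it permutes the factors. Choose one index $i$ in each orbit. Its stabiliser acts on $X_i$ without Schottky subgroups, and so has an orbit $O_i\subset\Cr(X_i)$ with $|O_i|\leq N(W_i)$. Setting $O_{g(i)}=gO_i$ defines $O_j$ unambiguously for all $j$. The set $\prod O_j$ is $G$-invariant and has at most $N(W)$ elements.
\end{proof}

\section{Random walks}\label{sec:walks}

\subsection{Finding a walk with positive drift}

Fix a base point $o\in X$. For a countable group $\Gamma$ acting on $X$, let $Y_\Gamma$ be the closed convex hull of $\Gamma o$; it is separable. A probability measure $\mu$ on $\Gamma$ is \textbf{admissible} if it is symmetric, its support generates $\Gamma$, and $\sum_g\mu(g)d(o,go)^2<\infty$. Such measures always exist. Let $Z_n=h_1\cdots h_n$, where the $h_i$ are independent of law $\mu$. Almost surely $d(o,Z_no)/n$ converges to a constant $\ell$, the \textbf{drift}. In what follows a point counts as a flat of dimension zero.

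\begin{theorem}[{Izeki \cite[Theorem~A]{Ize}}]\label{thm:izeki}
Let a countable group $\Gamma$ act by isometries on a complete \textup{CAT(0)} space $Y$ of finite telescopic dimension. If some admissible measure has drift zero, then $\Gamma$ fixes a point of $\bd Y$ or stabilises a flat in $Y$.
\end{theorem}

This applies to closed convex subspaces of $X$, which have finite geometric dimension and hence finite telescopic dimension \cite[\S2.1]{CLy}. We need a version for uncountable groups.

\begin{proposition}\label{prop:drift}
Let $G$ act on $X$, fixing no point of $\bd X$ and stabilising no flat. Then every countable subgroup of $G$ is contained in a countable subgroup carrying an admissible measure with positive drift.
\end{proposition}

\begin{proof}
For $H\leq G$, put
$$\varphi_H(x)=\sup_{h\in H}\big(d(x,hx)-d(o,ho)\big).$$
This function is non-negative and $2$-Lipschitz. By convexity, $H$ fixes $\xi\in\bd X$ if and only if $\varphi_H$ vanishes on the ray $[o,\xi)$. Call a countable subgroup $H$ \emph{good} if $\varphi_H=\varphi_G$ on $Y_H$. A good subgroup fixes no point of $\bd Y_H$.

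Every countable subgroup $H_0$ lies in a good one. Indeed, given $H_n$, choose a countable $H_{n+1}\geq H_n$ such that $\varphi_{H_{n+1}}=\varphi_G$ on a countable dense subset of $Y_{H_n}$. Then $\bigcup H_n$ is good.

Suppose that the conclusion fails for $H_0$. By Theorem~\ref{thm:izeki}, each good $H\geq H_0$ stabilises a flat in $Y_H$. Let $F_H$ be one of minimal dimension.

We claim that $F_H$ has no proper non-empty closed convex $H$-invariant subset $B$. The recession cone of such a set is invariant under the linear parts of the elements of $H$. If this cone is not a linear subspace, then its intersection with the orthogonal complement of its largest linear subspace is a non-zero pointed cone. The central direction of the latter is an $H$-fixed point of $\bd F_H$, which is impossible. If the recession cone is a linear subspace $V_0$, then $B$ is the product of $V_0$ and a bounded convex set. In that case $H$ stabilises a flat parallel to $V_0$, contradicting minimality. The claim follows.

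If $H_0\leq H\leq H'$ with $H$ and $H'$ good, the claim shows that the convex $H$-invariant function $d(\cdot,F_{H'})$ is constant on $F_H$. Hence $F_H$ is parallel to a subflat of $F_{H'}$. Choose $H$ with $\dim F_H$ maximal. Then $F_{H'}$ is parallel to $F_H$ for every good $H'\geq H$. Consequently $G$ preserves the parallel class of $F_H$. The union of the flats in this class splits as $F_H\times Z$, where $Z$ is a complete CAT(0) space (see \cite[\S2.3.3]{KL}), and $G$ acts on $Z$. Every countable subgroup of $G$ lies in some good $H'\geq H$, and so fixes a point of $Z$. Therefore $G$ has bounded orbits in $Z$, and fixes a point of $Z$. This point corresponds to a $G$-invariant flat, a contradiction.
\end{proof}

\subsection{The hitting measure}

Assume that $\mu$ is admissible and $\ell>0$. By the theorem of Karlsson and Margulis \cite[Theorem~2.1]{KM}, there is almost surely a geodesic ray $r$ issuing from $o$ such that
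\begin{equation}\label{eq:KM}
d\big(Z_no,r(\ell n)\big)/n\longrightarrow0.
\end{equation}
In particular $Z_no$ converges to $r(\infty)$ in the separable metrisable space $Y_\Gamma\cup\bd Y_\Gamma$. The law $\nu$ of the limit is the \textbf{hitting measure}. It is \textbf{stationary}: $\nu=\sum_g\mu(g)\,g_*\nu$.

\begin{lemma}\label{lem:hitting}
We have the following.
\begin{enumerate}[(i)]
\item For $\nu\otimes\nu$-almost every $(\xi,\eta)$, we have $\angle(\xi,\eta)=\pi$.
\item For all $\xi,\eta$ in the support of $\nu$, there is a sequence $(g_n)$ in $\Gamma$ with $g_no\to\xi$ and $g_n^{-1}o\to\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $(Z_n)$ and $(Z'_n)$ be independent walks with limits $\xi$ and $\eta$. By \eqref{eq:KM} and \cite[II.9.8]{BH}, the ratio $d(Z_no,Z'_no)/n$ tends almost surely to $2\ell\sin(\angle(\xi,\eta)/2)$. Since $\mu$ is symmetric, $Z_n^{-1}Z'_n$ has the law of $Z_{2n}$, so the same ratio tends to $2\ell$ in probability.

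(ii) Fix a compatible metric on $Y_\Gamma\cup\bd Y_\Gamma$. The distance from $Z_{2n}o$ to $Z_no$ tends to $0$ in probability. By symmetry, so does the distance from $Z_{2n}^{-1}o$ to $h_{2n}^{-1}\cdots h_{n+1}^{-1}o$. The latter point is independent of $Z_no$ and has the same law. Thus $(Z_{2n}o,Z_{2n}^{-1}o)$ converges in law to $\nu\otimes\nu$, which implies the assertion.
\end{proof}

\section{Affine buildings}\label{sec:affine}

\subsection{Straight sequences}

Let $X$ be of irreducible affine type. Its apartments are copies of a tessellated Euclidean space; let $V$ be the underlying vector space. The linear parts of the isometries preserving the tessellation form a finite group $K<\mathrm O(V)$, which contains $-1$. Computing $y-x$ in an apartment containing $x$ and $y$ yields a well defined element $v(x,y)\in V/K$. The map $v$ is symmetric and $\Aut(X)$-invariant, and it is $1$-Lipschitz in each variable by (B1). The \textbf{type} of $\eta\in\bd X$ is the $K$-orbit of unit vectors $\lim_t v(o,r(t))/t$, where $r$ is any ray pointing to $\eta$.

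\begin{lemma}\label{lem:straight}
Let $\Lambda$ be a $K$-orbit of unit vectors. There is $\eps>0$ with the following property. Let $L>0$ and $x_0,\dots,x_n\in X$. Assume that each $v(x_i,x_{i+1})/L$ is within $\eps$ of $\Lambda$, and that $d(x_{i-1},x_{i+1})\geq(2-\eps)L$ for $0<i<n$. Then $d(x_0,x_n)\geq nL/2$.
\end{lemma}

\begin{proof}
Choose $\gamma\in(0,1/2]$ such that $\langle u,u'\rangle\leq1-2\gamma$ for all distinct $u,u'\in\Lambda$, and then $\eps>0$ with $\eps+6\sqrt\eps<\gamma$. In an apartment containing $x_0$ and $x_1$, pick $u\in\Lambda$ within $\eps$ of $(x_1-x_0)/L$. Let $\eta$ be the point at infinity in the direction $-u$, and let $b_\eta$ be its Busemann function. Parametrise $[x_i,x_{i+1}]$ affinely by $c_i:[0,1]\to X$, and consider the convex functions $f_i=b_\eta\circ c_i/L$.

Each chamber lies in an apartment having $\eta$ at infinity. On such an apartment $b_\eta$ is affine, with gradient in $\Lambda$. Hence every right derivative of $f_i$ is within $\eps$ of an inner product of two elements of $\Lambda$. It follows that
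\begin{equation}\label{eq:gap}
\text{a right derivative of $f_i$ which exceeds $1-\gamma$ is at least $1-\eps$.}
\end{equation}
We prove by induction on $i$ that
\begin{equation}\label{eq:slopes}
f_i(\tfrac12)-f_i(0)\geq\tfrac12(1-\eps)-3\sqrt\eps
\qquad\text{and}\qquad
f_i(1)-f_i(\tfrac12)\geq\tfrac12(1-\eps).
\end{equation}
For $i=0$ this holds by the choice of $\eta$. Let $i>0$, put $m=c_{i-1}(1/2)$ and $m'=c_i(1/2)$, and let $z$ be the midpoint of $[m,m']$. Both $m$ and $m'$ are within $(1+\eps)L/2$ of $x_i$, while $d(m,m')\geq(1-2\eps)L$. The CAT(0) inequality gives
$$d(x_i,z)^2\leq\tfrac14\big((1+\eps)^2-(1-2\eps)^2\big)L^2\leq2\eps L^2.$$
Since $b_\eta$ is convex and $1$-Lipschitz, we obtain
$$b_\eta(m)+b_\eta(m')\geq2b_\eta(z)\geq2b_\eta(x_i)-3\sqrt\eps L.$$
Together with the second inequality of \eqref{eq:slopes} for $i-1$, this gives the first one for $i$. By convexity, the right derivatives of $f_i$ on $[1/2,1)$ are then at least $1-\eps-6\sqrt\eps>1-\gamma$. By \eqref{eq:gap} they are at least $1-\eps$, which completes the induction.

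Summing \eqref{eq:slopes} yields $d(x_0,x_n)\geq b_\eta(x_n)-b_\eta(x_0)\geq nL/2$.
\end{proof}

\begin{proposition}\label{prop:affine:free}
Let $X$ be of irreducible affine type and let $\Gamma$ be a countable group acting on $X$. If some admissible measure has drift $\ell>0$, then $\Gamma$ has a Schottky subgroup.
\end{proposition}

\begin{proof}
By \eqref{eq:KM}, the sequence $v(o,Z_no)/(\ell n)$ converges almost surely to the type of the limit point. This type is unchanged by shifting the sequence of increments. By ergodicity it is almost surely equal to a fixed orbit $\Lambda$. Let $\eps$ be given by Lemma~\ref{lem:straight}.

Let $g_1,\dots,g_4$ be independent copies of $Z_n$, and put $L=\ell n$. For $i\neq j$, each product $g_i^{\pm1}g_j^{\pm1}$ has the law of $Z_{2n}$. So, for $n$ large, it happens with positive probability that each $v(o,g_i^{\pm1}o)/L$ is within $\eps$ of $\Lambda$ and that $d(o,g_i^{\pm1}g_j^{\pm1}o)\geq(2-\eps)L$ for all $i\neq j$. Fix such elements, and set $a=g_1g_2$ and $b=g_3g_4$.

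A reduced word $w$ of length $k$ in $a,b$ expands to a product $s_1\cdots s_{2k}$ of elements $g_i^{\pm1}$ in which consecutive factors have distinct indices. Lemma~\ref{lem:straight} applies to the points $x_j=s_1\cdots s_jo$ and gives $d(o,wo)\geq kL$.
\end{proof}

\subsection{Counting points at infinity}

We recall the \textbf{transversal building} $X_\xi$ of a point $\xi\in\bd X$. Its apartments come from those apartments $A$ of $X$ with $\xi\in\bd A$, by retaining only the walls having $\xi$ at infinity. The stabiliser of $\xi$ acts on $X_\xi$, and there are equivariant maps
$$\Res(X)\to\Res(X_\xi)\qquad\text{and}\qquad\Cr(X_\xi)\to\Cr(X),$$
the first of which is coarsely Lipschitz \cite[Proposition~5.3 and Theorem~5.5]{CL}. We use this only for affine $X$, where $X_\xi$ is the usual affine building at infinity attached to $\xi$. It has smaller dimension than $X$, and all its irreducible factors are affine. Its finite Weyl group is the stabiliser of the direction $\xi$ in the finite Weyl group $\overline W$ of $X$.

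\begin{proposition}\label{prop:affine}
A building all of whose irreducible factors are affine has small orbits.
\end{proposition}

\begin{proof}
For such a building $N(W)=|\overline W|$. We argue by induction on the dimension, the case of a point being trivial. By Lemma~\ref{lem:product} we may assume $X$ irreducible. Let $G$ act without Schottky subgroups. If $G$ fixes a point of $X$ we are done. Otherwise, by Propositions~\ref{prop:drift} and~\ref{prop:affine:free}, it stabilises a non-empty set $\Delta\subset\bd X$ which is either a point or the boundary of a flat. In both cases $\Delta\subset\bd A$ for some apartment $A$, since flats lie in apartments \cite[Theorem~11.53]{AB}.

View $\bd A$ as the unit sphere of $V$. Let $U$ be the smallest intersection of reflecting hyperplanes of $\overline W$ containing $\Delta$ (possibly $U=V$), and let $\overline W_U$ be its pointwise stabiliser. Let $\mathcal T$ be the set of open simplices of the spherical building $\bd X$ which meet $\Delta$ and have maximal dimension among these. Then $\mathcal T$ is $G$-invariant, and consists of simplices of $\bd A$ which span $U$. Each of them is a face of exactly $|\overline W_U|$ chambers of $\bd A$, and no chamber has two faces spanning $U$. Hence $|\mathcal T|\cdot|\overline W_U|\leq|\overline W|$.

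Let $\xi$ be the circumcentre of an element of $\mathcal T$, so that $[G:G_\xi]\leq|\mathcal T|$. The group $G_\xi$ acts on $X_\xi$ without Schottky subgroups. By induction it has an orbit of cardinality at most $|\overline W_U|$ in $\Cr(X_\xi)$, and hence in $\Cr(X)$. The $G$-orbit containing the latter has at most $|\overline W|$ elements.
\end{proof}

\section{Non-affine buildings}\label{sec:nonaffine}

Throughout this section $(W,S)$ is irreducible, non-spherical and non-affine.

\subsection{Residues carrying a subset}

For $J\subset S$, let $J^\perp$ be the set of elements of $S\setminus J$ commuting with $J$. If $\varnothing\neq J\neq S$, then $J\cup J^\perp\neq S$ by irreducibility. We need the following consequence of the work of Deodhar \cite[Proposition~5.5]{Deo}; see also \cite[\S3.1]{Kra} and \cite[Lemma~2.1]{CM}.

\begin{enumerate}
\item[(D)] If $J$ has no spherical component and $wW_{J'}w^{-1}=W_J$, then $J'=J$ and $w\in W_{J\cup J^\perp}$. In particular the normaliser of $W_J$ is $W_{J\cup J^\perp}$.
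\end{enumerate}

Say that a residue \textbf{carries} a subset $Z\subset X$ if $Z$ lies in a bounded neighbourhood of it.

\begin{lemma}\label{lem:carry}
Let $Z$ be an unbounded set carried by a proper residue. Then all residues of minimal rank carrying $Z$ have the same type $J$ and lie in a single residue $R(Z)$ of type $J\cup J^\perp$. This residue is proper.
\end{lemma}

\begin{proof}
Let $R,R'$ be two such residues, of types $J,J'$. Then $J$ is non-empty and, by minimality, has no spherical component. Projections do not increase the gallery distance, so the residue $\proj_R(R')$ carries $Z$. By minimality $\proj_R(R')=R$, and similarly $\proj_{R'}(R)=R'$. In an apartment meeting both, $R$ and $R'$ are therefore crossed by the same walls, and so have the same stabiliser in $W$. Now apply (D).
\end{proof}

The assignment $Z\mapsto R(Z)$ is $\Aut(X)$-equivariant, and is unaffected if $Z$ is replaced by a set at finite Hausdorff distance. In particular, each non-generic $\xi\in\bd X$ determines a proper residue $R(\xi)=R([o,\xi))$, equivariantly in $\xi$.

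\begin{lemma}\label{lem:noresidue}
Let $G$ act on $X$ and stabilise no proper residue.
\begin{enumerate}[(i)]
\item $G$ has no finite orbit of proper residues.
\item Some countable subgroup of $G$ stabilises no proper residue.
\item Let $Y\subset X$ be a separable closed convex $G$-invariant subset and $\nu$ a Borel probability measure on $\bd Y$. Assume that $\nu$ is $G$-invariant, or that $G$ is countable and $\nu$ is stationary for an admissible measure. Then $\nu$-almost every point is generic.
\end{enumerate}
\end{lemma}

\begin{proof}
Spherical residues are proper, so the orbit $Go$ is unbounded.

(i) A proper residue with finite orbit would carry $Go$, and $G$ would stabilise $R(Go)$.

(ii) Suppose not. Among the countable subgroups $H$ with $Ho$ unbounded, choose one maximising the minimal rank of a residue carrying $Ho$. Let $g\in G$ and $H'=\langle H,g\rangle$. A residue of minimal rank carrying $H'o$ is also one of minimal rank carrying $Ho$. Hence $R(Ho)=R(H'o)$, and this residue is stabilised by $g$. As $g$ is arbitrary, this is a contradiction.

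(iii) Fix a countable dense subset of $Y$. An open cell which meets $Y$ is a face of the open cell containing some point of this subset. Thus $Y$ is covered by countably many chambers. Add an apartment through each pair of these chambers, and repeat countably many times. This produces a countable sub-building $X'\supset Y$ of type $(W,S)$. Let $\mathcal R$ be the countable set of proper residues of $X$ containing a chamber of $X'$.

By (B2), a ray of $Y$ lies in an apartment of $X'$. Retracting onto this apartment, we see that if a proper residue carries the ray, then so does an element of $\mathcal R$ of the same type. The sets $\bd R$ with $R\in\mathcal R$ are closed. It follows that the non-generic points of $\bd Y$ form a Borel set, on which $\xi\mapsto R(\xi)$ is a Borel map with countable range.

If this set had positive measure, we would obtain a non-zero finite measure, invariant or stationary, on a countable $G$-set of proper residues. Its atoms of maximal mass would form a finite $G$-invariant set, contradicting (i).
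\end{proof}

\subsection{Chains of roots}

In this subsection we work in a single apartment $A$, on which $W$ acts, and we take a base point $o\in A$ lying on no wall. \textbf{Roots} are closed half-apartments; they are convex. The root $\alpha$ has wall $\partial\alpha$, opposite $-\alpha$ and reflection $r_\alpha$. There are constants $D,\kappa\geq1$ with the following properties.

\begin{enumerate}
\item[(W1)] A family of pairwise intersecting walls has at most $D$ members \cite{NR}.
\item[(W2)] The number of roots containing $x$ but not $y$ lies between $d(x,y)/\kappa-\kappa$ and $\kappa\, d(x,y)+\kappa$.
\end{enumerate}

We write $\Pc(E)$ for the smallest parabolic subgroup containing $E\subset W$. A proper inclusion of parabolic subgroups increases the rank, so monotone sequences of them are eventually constant. A \textbf{chain} is an infinite sequence of roots $\ba=(\alpha_1\supsetneq\alpha_2\supsetneq\cdots)$. We denote by $P(\ba)$ the eventual value of $\Pc(\{r_{\alpha_i}\mid i\geq n\})$. The product of any two of these reflections has infinite order, so $P(\ba)$ is irreducible, infinite and non-Abelian.

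We quote two facts. The first is \cite[Lemma~17]{Cap}. The second is the \textbf{Grid Lemma} of Caprace and Przytycki \cite[Lemma~2.8]{CM}.

\begin{enumerate}
\item[(W3)] If $\alpha\supset\beta\supset\gamma$ are roots, then $r_\beta\in\Pc(\{r_\alpha,r_\gamma\})$.
\item[(W4)] There is a constant $k_0$ as follows. Let $\mathcal A$ and $\mathcal B$ be finite nested families of more than $2k_0+1$ roots each, such that every wall of $\mathcal A$ meets every wall of $\mathcal B$. Let $\mathcal A'$ be obtained from $\mathcal A$ by deleting the first and last $k_0$ roots. Identifying roots with their reflections, either $\Pc(\mathcal A)=\Pc(\mathcal B)$ is irreducible affine, or $\Pc(\mathcal A')$ commutes with $\Pc(\mathcal B)$.
\end{enumerate}

\begin{lemma}\label{lem:grid}
Let $\ba,\bb$ be chains such that, for each large $i$, the wall $\partial\alpha_i$ meets $\partial\beta_j$ for all but finitely many $j$. Then $P(\ba)$ and $P(\bb)$ either commute, or coincide and are affine.
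\end{lemma}

\begin{proof}
Choose a long segment $\mathcal A$, far out in $\ba$, with $\Pc(\mathcal A')=\Pc(\mathcal A)=P(\ba)$. Then choose a long segment $\mathcal B$ of $\bb$ with $\Pc(\mathcal B)=P(\bb)$, so far out that its walls meet all those of $\mathcal A$. Apply (W4).
\end{proof}

For $\xi\in\bd A$, let $\Phi(\xi)$ be the set of roots which do not contain $o$ and whose interior meets the ray $[o,\xi)$. By convexity of $-\alpha$, the ray never leaves the interior of such a root $\alpha$ after entering it. Thus two members of $\Phi(\xi)$ with disjoint walls are nested. By (W1) and Dilworth's theorem, $\Phi(\xi)$ is a union of at most $D$ totally ordered subsets. By (W2) it is infinite, and each of its members is contained in only finitely many others. Therefore \emph{$\Phi(\xi)$ is the union of a finite set and finitely many chains, and each of its infinite subsets contains a chain}.

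Call $\xi$ \textbf{full} if $\Phi(\xi)$ contains a chain $\ba$ with $P(\ba)=W$.

\begin{lemma}\label{lem:full}
Let $\xi,\zeta\in\bd A$.
\begin{enumerate}[(i)]
\item If $\xi$ is generic, then it is full.
\item If $\xi$ is full and $\Phi(\xi)\cap\Phi(\zeta)$ is infinite, then $\zeta$ is full, and the symmetric difference of $\Phi(\xi)$ and $\Phi(\zeta)$ is finite.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ba,\bb$ be chains in $\Phi(\xi)$. Say that they are \emph{interlaced} if each term of either chain contains a term of the other. In that case $P(\ba)=P(\bb)$ by (W3). If they are not interlaced then, after exchanging them if necessary, $\alpha_i$ contains no $\beta_j$ once $i$ is large. As $\alpha_i$ is contained in only finitely many $\beta_j$, Lemma~\ref{lem:grid} applies. In all cases $P(\bb)$ normalises $P(\ba)$.

(i) Suppose that $P(\ba)\neq W$ for some chain $\ba$ in $\Phi(\xi)$. By (D), the normaliser $P$ of $P(\ba)$ is a proper parabolic subgroup. By the above, $r_\beta\in P$ for all but finitely many $\beta\in\Phi(\xi)$. Let $R$ be a residue of $A$ with stabiliser $P$, and let $C$ be a chamber containing a point $x\in[o,\xi)$. The gallery distance from $C$ to $R$ is the number of walls separating $C$ from $R$. The reflection in such a wall is not in $P$. Moreover the wall either separates $o$ from $R$, or contains $x$, or bounds a root of $\Phi(\xi)$. The number of such walls is therefore bounded independently of $x$. Thus $R$ carries $[o,\xi)$, and $\xi$ is not generic.

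(ii) Let $\ba$ be a chain in $\Phi(\xi)$ with $P(\ba)=W$. Since $W$ is not affine and commutes with no $P(\bb)$, every chain $\bb$ in $\Phi(\xi)$ is interlaced with $\ba$. Hence $P(\bb)=W$, and $\Phi(\xi)$ differs by a finite set from its subset
$$\{\gamma\mid o\notin\gamma\text{ and }\gamma\supset\beta_j\text{ for some }j\}.$$
Take $\bb$ inside $\Phi(\xi)\cap\Phi(\zeta)$. Then $\zeta$ is full, and the same description applies to $\Phi(\zeta)$.
\end{proof}

\begin{lemma}\label{lem:angle}
There is $\theta<\pi$ with the following property. Let $(y_n)$ and $(x_n)$ be sequences in $A$ converging to $\xi$ and $\zeta$ in $\bd A$. If $\xi$ is generic and $(x_n|y_n)_o\to\infty$, then $\angle(\xi,\zeta)\leq\theta$.
\end{lemma}

\begin{proof}
We first show that $\Phi(\xi)$ and $\Phi(\zeta)$ differ by a finite set. We have $d(o,[y_n,x_n])\geq(x_n|y_n)_o\to\infty$. By Alexandrov's lemma \cite[I.2.16]{BH}, comparison angles satisfy
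$$\overline\angle_o(y,z)+\overline\angle_o(z,x)\leq\overline\angle_o(y,x)\qquad\text{for }z\in[y,x].$$
Fix an integer $m>\pi\kappa^2$. Cutting off successive pieces of comparison angle $\pi/m$, we subdivide $[y_n,x_n]$ into $m$ possibly degenerate segments, each of comparison angle at most $\pi/m$ at $o$. Since $A$ is proper, we may pass to a subsequence along which the subdivision points converge to points $\xi=\zeta_0,\zeta_1,\dots,\zeta_m=\zeta$ of $\bd A$. By \cite[II.9.16]{BH} we have $\angle(\zeta_k,\zeta_{k+1})\leq\pi/m$. The rays $r_k=[o,\zeta_k)$ thus satisfy $d(r_k(t),r_{k+1}(t))\leq\pi t/m$.

By (W2), at least $t/\kappa-\kappa$ roots contain $o$ but not $r_k(t)$, and at most $\kappa\pi t/m+\kappa$ of these contain $r_{k+1}(t)$. The opposites of the remaining ones belong to $\Phi(\zeta_k)\cap\Phi(\zeta_{k+1})$. By the choice of $m$, this intersection is infinite. Our assertion follows by $m$ applications of Lemma~\ref{lem:full}.

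Now write $r=[o,\xi)$ and $r'=[o,\zeta)$. As $t\to\infty$, at least $t/\kappa-O(1)$ roots of $\Phi(\xi)\cap\Phi(\zeta)$ contain $r(t)$. Among these, at least $t/(\kappa D)-O(1)$ are nested; let $\alpha$ be the smallest. By (W2) we have $d(o,\alpha)\geq ct$ for large $t$, where $c=1/(2\kappa^2D)$. The convex function $d(\cdot,\alpha)$ eventually vanishes along $r'$, so $d(r'(t),\alpha)\leq d(o,\alpha)$. It also vanishes at $r(t)$. The midpoint $z$ of $[r(t),r'(t)]$ therefore satisfies $d(z,\alpha)\leq d(o,\alpha)/2$, whence $d(o,z)\geq ct/2$. The CAT(0) inequality gives
$$d(r(t),r'(t))^2\leq4t^2-4d(o,z)^2\leq(4-c^2)t^2.$$
So we may take $\theta=2\arcsin\sqrt{1-c^2/4}$.
\end{proof}

\begin{lemma}\label{lem:finite}
If $\xi\in\bd A$ is generic, then some ray of $A$ pointing to $\xi$ is contained in every wall having $\xi$ at infinity.
\end{lemma}

\begin{proof}
Let $\mathcal M$ be the set of these walls; their reflections are exactly the reflections fixing $\xi$. Let $\bb$ be a chain in $\Phi(\xi)$ with $P(\bb)=W$. By (W2), the ray $[o,\xi)$ goes arbitrarily deep into each $\beta_j$, and $\bigcap\beta_j=\varnothing$. Hence any ray pointing to $\xi$ crosses $\partial\beta_j$ for all large $j$. In particular each wall of $\mathcal M$ meets all but finitely many $\partial\beta_j$.

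If $\mathcal M$ were infinite, it would contain two disjoint walls by (W1). The infinite dihedral group generated by their reflections would yield a chain with all its walls in $\mathcal M$. This contradicts Lemma~\ref{lem:grid}. So the reflections fixing $\xi$ form a finite set of involutions which is closed under mutual conjugation. By Dicman's lemma they generate a finite group. This group fixes a point $p\in A$, and hence the ray $[p,\xi)$.
\end{proof}

\subsection{Generic points of the building}

We return to the building $X$. Notice that a generic point of $\bd X$ is generic in every apartment whose boundary contains it.

A pair $\xi,\eta\in\bd X$ is called \textbf{visible} if there are neighbourhoods $U$ of $\xi$ and $U'$ of $\eta$ in $\overline X$ such that $(x|y)_o$ is bounded for $x\in U\cap X$ and $y\in U'\cap X$. This does not depend on $o$. The endpoints of a line bounding a flat half-plane do not form a visible pair, as one sees from the points with coordinates $(\pm n,n^{3/4})$.

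\begin{proposition}\label{prop:visible}
If $\xi\in\bd X$ is generic and $\angle(\xi,\eta)=\pi$, then the pair $\xi,\eta$ is visible.
\end{proposition}

\begin{proof}
Otherwise there are sequences $y_n\to\xi$ and $x_n\to\eta$ with $(x_n|y_n)_o\to\infty$. Let $r$ be a ray pointing to $\xi$ and $A$ an apartment containing it. By \cite[II.9.8]{BH} we have $\angle_{r(t)}(\xi,\eta)\to\pi$. Choose $p=r(t)$ with $\angle_p(\xi,\eta)>\theta$, where $\theta$ is as in Lemma~\ref{lem:angle}. Let $C$ be a chamber of $A$ containing $r([t,t+\delta])$ for some $\delta>0$, and let $\rho=\rho_{A,C}$.

By (B1), the map $\rho$ takes geodesics issuing from $p$ to geodesics and preserves the angles they make with $[p,\xi)$. Hence $\rho(y_n)\to\xi$, and $\rho(x_n)$ converges to some $\zeta\in\bd A$ with $\angle(\xi,\zeta)\geq\angle_p(\xi,\zeta)>\theta$. On the other hand (B1) also gives $(\rho(x_n)|\rho(y_n))_p\geq(x_n|y_n)_p\to\infty$. This contradicts Lemma~\ref{lem:angle}.
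\end{proof}

\begin{proposition}\label{prop:generic}
There is an $\Aut(X)$-equivariant map from the set of generic points of $\bd X$ to $\Cr(X)$.
\end{proposition}

\begin{proof}
Let $\xi$ be generic. Choose an apartment $A$ with $\xi\in\bd A$, and a ray $r\subset A$ as in Lemma~\ref{lem:finite}. Given $\sigma\in\Res(X)$, let $r_\sigma$ be the ray from the centre of $\sigma$ to $\xi$. By (B2), some apartment $A'$ contains a chamber of $\sigma$ and a subray $r'$ of $r$; it then contains $r_\sigma$. By (B3), every wall of $A'$ having $\xi$ at infinity contains $r'$.

Let $M$ be a wall of $A'$ through the centre of $\sigma$. If $\xi\in\bd M$, then $M$ contains both $r'$ and $r_\sigma$. If not, these two asymptotic rays diverge from $M$ on the same side. For $x\in A'$, the residue $\proj_\sigma(\supp(x))$ is determined by the position of $x$ relative to these finitely many walls. It follows that $\proj_\sigma(\supp(r(t)))$ and $\proj_\sigma(\supp(r_\sigma(t)))$ are eventually constant, with the same value $f_\xi(\sigma)$.

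The first description shows that $f_\xi=\lim_n\supp(r(n))$ belongs to $\Cr(X)$. The second involves no choices, so $\xi\mapsto f_\xi$ is equivariant.
\end{proof}

\subsection{Ping-pong}

Recall that a hyperbolic isometry has \textbf{rank one} if its axes bound no flat half-plane. It is \textbf{contracting} if the balls disjoint from an axis have uniformly bounded projections on that axis. For automorphisms of a building, locally finite or not, the two notions coincide \cite[Theorem~5.1]{CF}.

\begin{proposition}\label{prop:pingpong}
Let $\Gamma$ be a countable group acting on $X$ and stabilising no proper residue. If some admissible measure has positive drift, then $\Gamma$ has a Schottky subgroup whose non-trivial elements are contracting.
\end{proposition}

\begin{proof}
Let $\mathcal L=\{a,a^{-1},b,b^{-1}\}$ be a set of four letters. By Lemmas~\ref{lem:hitting}(i) and~\ref{lem:noresidue}(iii), the support of the hitting measure contains generic points $\xi_s$, $s\in\mathcal L$, at pairwise angle $\pi$. Proposition~\ref{prop:visible} provides open neighbourhoods $U_s$ of $\xi_s$ in $\overline X$ and $B>0$ such that $(x|y)_o\leq B$ whenever $x\in U_s\cap X$, $y\in U_t\cap X$ and $s\neq t$. Choose closed neighbourhoods $U'_s\subset U_s$ of $\xi_s$.

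We claim that if $y_n\to\xi_s$ and $(o|x_n)_{y_n}\leq B$, then $x_n\to\xi_s$. Put $p=d(o,y_n)$, $q=d(o,x_n)$ and $\phi=\overline\angle_o(x_n,y_n)$. The hypothesis reads $d(x_n,y_n)\leq q-p+2B$. Hence $q\to\infty$ and, once $p\geq B$,
$$4pq\sin^2(\phi/2)=d(x_n,y_n)^2-(q-p)^2\leq4B(q-p)+4B^2\leq4Bq.$$
So $\phi\to0$, and the claim follows.

By the claim and Lemma~\ref{lem:hitting}(ii), we can choose $a,b\in\Gamma$ such that, for each $s\in\mathcal L$,
$$d(o,so)\geq2B+1\qquad\text{and}\qquad\{x\in X\mid(o|x)_{so}\leq B\}\subset U'_s.$$
In particular $so\in U'_s$. We show by induction on the length that a reduced word $w$ with first letter $s$ satisfies $wo\in U'_s$ and $d(o,wo)\geq|w|$. Write $w=sw'$, where $w'$ has first letter $t\neq s^{-1}$. Then $s^{-1}o\in U_{s^{-1}}$ and $w'o\in U_t$, so
$$(o|wo)_{so}=(s^{-1}o|w'o)_o\leq B.$$
Hence $wo\in U'_s$ and $d(o,wo)\geq d(o,so)+d(o,w'o)-2B\geq|w|$. Thus $\langle a,b\rangle$ is a Schottky subgroup.

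Each of its non-trivial elements is conjugate to a cyclically reduced word $w$, which is hyperbolic because its orbits are unbounded. The first letters $s$ of $w$ and $t$ of $w^{-1}$ are distinct, and $w^ko\in U'_s$, $w^{-k}o\in U'_t$ for all $k>0$. The endpoints of an axis of $w$ therefore lie in $U_s$ and $U_t$. They form a visible pair, so $w$ has rank one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonaffine}]
Assume that (a) fails; in particular $G$ fixes no point of $X$. If $G$ fixes $\xi\in\bd X$, then $\xi$ is generic, since otherwise $G$ would stabilise $R(\xi)$. So (b) holds.

Suppose next that $G$ stabilises a flat $F$. By Lemma~\ref{lem:noresidue}(iii), almost every point of the sphere $\bd F$ is generic for the uniform measure. By Proposition~\ref{prop:visible}, a generic point and its antipode form a visible pair. Hence $F$ contains no half-plane. It is thus a line, both of its endpoints are generic, and (b) holds. Moreover $G$ fixes no point of this line, so some element of $G$ translates it non-trivially. This element has rank one.

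In the remaining case, Lemma~\ref{lem:noresidue}(ii) and Proposition~\ref{prop:drift} yield a countable subgroup to which Proposition~\ref{prop:pingpong} applies, so (c) holds. In each of the last two cases we have found a contracting isometry, which proves the final assertion.
\end{proof}

\section{Finite orbits in the combinatorial bordification}\label{sec:final}

The type $(W,S)$ is again arbitrary.

\subsection{Existence of small orbits}

\begin{proposition}\label{prop:small}
Every building of finite rank has small orbits.
\end{proposition}

\begin{proof}
We use induction on $|S|$. By Lemma~\ref{lem:product} we may assume $X$ irreducible. If $X$ is spherical, then it is itself a point of $\Cr(X)$ fixed by $\Aut(X)$. If it is affine, Proposition~\ref{prop:affine} applies.

In the remaining case, a group without Schottky subgroups satisfies (a) or (b) of Theorem~\ref{thm:nonaffine}. In case (a) it stabilises a residue of type $J\neq S$. Since $N(W_J)\leq N(W)$, we conclude by induction and Lemma~\ref{lem:residue}. In case (b), Proposition~\ref{prop:generic} gives an orbit of cardinality at most $2\leq N(W)$.
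\end{proof}

\subsection{The structure of stabilisers}

We recall the following from \cite[Propositions~2.30 and~2.31, Theorem~6.1]{CL}. To $x\in\Res(X)$ and $f\in\Cr(X)$ is equivariantly attached a \textbf{sector} $Q(x,f)$ pointing to $f$. It is a non-empty set of spherical residues lying in an apartment. Any two sectors pointing to $f$ contain a third one. Some sequence $(x_n)$ of spherical residues converges to $f$ and is eventually contained in each sector pointing to $f$. Finally, for an apartment $A$, the stabiliser in $W$ of any point of $\Cr(A)$ is amenable. It is therefore finitely generated and virtually Abelian, by \cite[Corollary~B]{AdB}.

\begin{lemma}\label{lem:stabiliser}
Let $H$ act on $X$ by type-preserving automorphisms and fix $f\in\Cr(X)$. Let $L_f$ consist of those $h\in H$ which fix every residue of some sector pointing to $f$. Then $L_f$ is a locally elliptic normal subgroup, and $H/L_f$ is finitely generated and virtually Abelian.
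\end{lemma}

\begin{proof}
All sectors in this proof point to $f$. They are permuted by $H$, and any finitely many of them contain a common one. This gives the assertions on $L_f$.

Let $A$ be an apartment containing a sector $Q$, and let $W$ act on $A$. The pairs $(h,w)\in H\times W$ such that $h$ and $w$ agree on some sector contained in $A$ form a subgroup $\Omega$. Given $h\in H$, choose a sector $Q'\subset Q\cap h^{-1}Q$. Then $hQ'\subset A\cap hA$, so by (B3) the element $h$ agrees on $Q'$ with an element of $W$. Thus $\Omega$ projects onto $H$. Since $(h,1)\in\Omega$ implies $h\in L_f$, the group $H/L_f$ is a quotient of the image $W'$ of $\Omega$ in $W$.

If $(h,w)\in\Omega$, then $wx_n=hx_n$ for large $n$, and this sequence converges to $f$. Hence $W'$ fixes the limit of $(x_n)$ in $\Cr(A)$, and so is finitely generated and virtually Abelian.
\end{proof}

\subsection{Optimality of the bound}

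\begin{proposition}\label{prop:sharp}
Let $A$ be the thin building of type $(W,S)$. Some virtually Abelian subgroup of $W$ has no orbit of cardinality less than $N(W)$ in $\Cr(A)$.
\end{proposition}

\begin{proof}
Let $J_1,\dots,J_k$ be the non-spherical components of a subset of $S$ realising the maximum $N(W)$. If $J_i$ is affine, put $G_i=W_{J_i}$. Otherwise let $G_i<W_{J_i}$ be generated by two reflections with disjoint walls; these exist by (W1). Put $G=G_1\times\dots\times G_k$.

Let $f\in\Cr(A)$ have a finite $G$-orbit. For each root $\alpha$, all residues close enough to $f$ are in the same position relative to $\alpha$: inside it, on its wall, or outside it. We record this position by a sign $e(\alpha)\in\{+,0,-\}$, which depends equivariantly on $f$. The function $e$ cannot vanish on two roots with disjoint walls. Let $e_i$ be its restriction to the roots whose reflection lies in $W_{J_i}$. For $j\neq i$, the group $G_j$ fixes each of these roots. So it suffices to show that the stabiliser of $e_i$ in $G_i$ has index at least $n(J_i)$.

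If a reflection $r_\alpha$ fixes $e_i$, then $e(\alpha)=0$. This settles the case where $J_i$ is not affine.

Suppose that $J_i$ is affine. Then $e_i$ is fixed by a finite index subgroup of the translation lattice. Being monotone and periodic on each family of nested parallel roots, $e_i$ is constant on that family, and hence non-zero. It thus descends to a sign function on the finite root system. Comparing with a residue close to $f$ on the finitely many walls through a special vertex, we see that this is the sign function of a Weyl chamber. The finite Weyl group acts freely on Weyl chambers, so the index is at least $n(J_i)$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:small} shows that (i) implies (iii), which implies (ii).

Assume (ii) and let $O$ be a finite orbit. The type-preserving elements fixing $O$ pointwise form a normal subgroup $H$ of finite index in $G$. With the notation of Lemma~\ref{lem:stabiliser}, the group $L=\bigcap_{f\in O}L_f$ is locally elliptic and normal in $G$, and $H/L$ embeds in $\prod_{f\in O}H/L_f$. This proves (iv).

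Assume (iv). The non-trivial elements of a Schottky subgroup have unbounded orbits, so such a subgroup would embed in the virtually Abelian group $G/L$. This is impossible, and (i) follows.

The last assertion is Proposition~\ref{prop:sharp}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:amenable}]
An amenable locally compact group has no discrete free subgroup of rank two. A Schottky subgroup is discrete, since it meets trivially the stabiliser of a chamber, which is open. So a group with no discrete free subgroup of rank two has an orbit of cardinality at most $N(W)$, by Theorem~\ref{thm:main}. Finally, a closed subgroup with a finite orbit has a closed amenable subgroup of finite index by \cite[Theorem~1]{CL}, and is therefore amenable.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tits}]
A subgroup containing no free group of rank two satisfies Theorem~\ref{thm:main}(iv). The finitely generated subgroups of $L$ lie in point stabilisers, so $L$ is locally finite. If these stabilisers have bounded order, then $L$ is finite. A finitely generated finite-by-(virtually Abelian) group is virtually Abelian, see \cite[II.7.9]{BH}.
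\end{proof}

\end{document}
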